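\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{question}[thm]{Question}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\LS}{\operatorname{LS}}
\newcommand{\EM}{\operatorname{EM}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\gtp}{\operatorname{gtp}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\sea}{\mathfrak{C}}
\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bd}{\bar{d}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\uphar}
\newcommand{\uphar}{\upharpoonright}
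\newcommand{\leg}{\trianglelefteq}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}.}

\title[Eventual solvability and measurable cardinals]{Shelah's eventual solvability conjecture and measurable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solvability is Shelah's proposed definition of superstability for abstract elementary classes (AECs). He conjectured that an AEC which is solvable in one high-enough cardinal is solvable in all high-enough cardinals. We settle the status of this conjecture: it is equivalent to a large cardinal axiom.

\begin{thm}
Shelah's eventual solvability conjecture holds if and only if there is a proper class of measurable cardinals.
\end{thm}

Neither amalgamation nor tameness is assumed. The equivalence holds separately for each bound on the L\"owenheim-Skolem-Tarski number. We also show that, under the weak generalized continuum hypothesis, any counterexample has arbitrarily large maximal models.
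\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Superstability has many equivalent definitions in first-order logic, and it is not obvious which one should be used for abstract elementary classes (AECs). Shelah's proposal \cite[Definition IV.1.4]{shelahbook} is \emph{solvability}. An AEC is solvable in $\lambda$ if it has a superlimit model of size $\lambda$ which a single Ehrenfeucht-Mostowski (EM) blueprint generates from every linear order of size $\lambda$. For classes with arbitrarily large models, this is a weakening of categoricity in $\lambda$. For solvability to be a dividing line, it should not depend on the cardinal. This is the content of \cite[Conjecture N.4.4]{shelahbook}:

\begin{conjecture}[Shelah's eventual solvability conjecture]\label{conj}
For every infinite cardinal $\sigma$ there is a cardinal $\mu$ with the following property. If $K$ is an AEC with $\LS (K) \le \sigma$ which is solvable in some $\lambda \ge \mu$, then $K$ is solvable in all $\lambda \ge \mu$.
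\end{conjecture}

Grossberg and Vasey \cite{gv} showed that in tame AECs with amalgamation, solvability eventually agrees with the other definitions of superstability. Vasey \cite{solv} proved that solvability transfers downward in AECs with amalgamation and no maximal models, which gives the conjecture for such classes. As far as we know, this is the best earlier result. The parallel conjecture for categoricity was derived from a proper class of strongly compact cardinals by Shelah and Vasey \cite{sv}, and a proof in ZFC appears in the recent preprint \cite{oai}. We use neither result.

One might now expect Conjecture \ref{conj} to be a theorem of ZFC too. We show that it is not, and we find exactly the axiom that it needs.

\textbf{Theorem \ref{main}.} For each infinite cardinal $\sigma$, Conjecture \ref{conj} holds for $\sigma$ if and only if there is a measurable cardinal above $\sigma$.

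In particular the conjecture is false in $L$, already for countable vocabularies. Its version with the usual Hanf number as the threshold is refutable in ZFC (Corollary \ref{hanf}). The counterexample has maximal models. In $L$ this cannot be avoided:

\textbf{Theorem \ref{wgch}.} Assume that $2^\nu < 2^{\nu^+}$ for all high-enough $\nu$. Let $K$ be an AEC whose maximal models are bounded in size. If $K$ is solvable in unboundedly many cardinals, then it is solvable on a tail of cardinals.

The positive results follow the strategy of Vasey's \cite{indep}. There, one restricts to sufficiently saturated models, where a type is controlled by a small set in which it is satisfiable (it is a coheir). The local character of this notion is derived from categoricity, moved upward using tameness, and then used to prove that a model is saturated whatever the cofinality of its size. We do the same with averages of sequences, which are coheirs over those sequences. Lemma \ref{avg-lem} gives local character and tameness, and Theorem \ref{succ} gives saturation.

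In \cite{indep}, amalgamation and tameness are hypotheses. We have neither, so we must first produce a notion of type. The key is Theorem \ref{ec}: large superlimits are existentially closed for infinite tuples. Shelah proved results of this kind for tuples of length $\kappa$ in cardinals $\lambda = \lambda^\kappa$ \cite[\S IV.1]{shelahbook}. Boney and Vasey \cite{bv} pointed out a gap in his argument for removing the cardinal arithmetic. We avoid the difficulty by first working in a model of size $\lambda^\kappa$ and then shrinking the skeleton of an EM model containing it.

Several other ideas are borrowed. Counting types over a well-ordered skeleton goes back to Morley, and is used for AECs in \cite{sh394}. Obtaining amalgamation from iterated ultrapowers is an idea of Kolman and Shelah \cite{ks}. The counterexample builds on work of Baldwin and Shelah \cite{bash} and of Boney and Souldatos \cite{bs}, where extending a model would create a countably complete ultrafilter. In \cite{bs} this is used to make joint embedding both hold and fail cofinally below the first measurable. We need much more than joint embedding at the good cardinals. To get it, we code the relations so that they become trivial in the universal model.

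Section \ref{prelim} fixes notation. Sections \ref{ec-sec}--\ref{avg-sec} develop types and averages. Section \ref{up-sec} proves in ZFC that solvability transfers upward for as long as the superlimits are amalgamation bases, and Section \ref{ap-sec} gives conditions under which they are. Section \ref{ex-sec} contains the counterexample and can be read right after Section \ref{prelim}. The main theorems are in Section \ref{main-sec}.

\section{Preliminaries}\label{prelim}

We assume familiarity with AECs and Galois types. We write $\le$ for the ordering of an AEC $K$. Embeddings between members of $K$ are $K$-embeddings, and increasing chains need not be strictly increasing. A model $M$ is an \emph{amalgamation base} if any two extensions of $M$ of size $\|M\|$ can be amalgamated over $M$.

\begin{defin}
$M \in K_\lambda$ is \emph{superlimit} if:
\begin{enumerate}
\item Every member of $K_\lambda$ embeds into $M$.
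\item $M$ has a proper extension.
\item The union of any increasing chain of copies of $M$, of limit length less than $\lambda^+$, is isomorphic to $M$.
\end{enumerate}
\end{defin}

Two superlimits of the same size are isomorphic: embed them alternately into each other $\omega$ times and take the union.

\begin{defin}
A \emph{blueprint for $K$} is an EM blueprint $\Phi$, proper for linear orders, whose vocabulary contains that of $K$ and has size at most $\LS (K)$, and which satisfies the following. Write $\EM (I)$ for the reduct to the vocabulary of $K$ of the model generated by the linear order $I$. Then $\EM (I) \in K$, and every order embedding $h: I \to J$ induces a $K$-embedding $\EM (I) \to \EM (J)$, also called $h$.

$\Phi$ \emph{witnesses solvability in $\lambda \ge \LS (K)$} if $\EM (I)$ is superlimit whenever $|I| = \lambda$. $K$ is \emph{solvable in $\lambda$} if some blueprint witnesses it.
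\end{defin}

Each element of $\EM (I)$ has the form $t (s)$, with $t$ a term and $s$ a finite increasing tuple from $I$. We say that $I_0 \subseteq I$ \emph{supports} a set or tuple if the latter is contained in $\EM (I_0)$. We write $t (r, s)$ when the argument is split into two disjoint increasing tuples.

We will use three known results.

\begin{fact}[By Lemma II.1.14 in \cite{shelahbook} and back and forth]\label{sat-fact}
Let $\nu \ge \LS (K)$. Let $K' \subseteq K_\nu$ be closed under isomorphisms and under unions of increasing chains of length less than $\nu^+$, and assume $K'$ has amalgamation. For $\ell = 1,2$, let $M_\ell \in K_{\nu^+}$ be the union of an increasing continuous chain in $K'$. Assume that $M_\ell$ realizes all Galois types (computed in $K'$) over each of its submodels in $K'$. If $N_\ell \le M_\ell$ are in $K'$, then any isomorphism $N_1 \cong N_2$ extends to an isomorphism $M_1 \cong M_2$.
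\end{fact}

\begin{fact}[Section 4 of \cite{boney}]\label{los}
Let $U$ be a $\theta$-complete ultrafilter, where $\theta > \LS (K)$. The ultrapower by $U$ sends members of $K$ to members of $K$ and $K$-embeddings to $K$-embeddings. The diagonal maps are $K$-embeddings.
\end{fact}

\begin{fact}[Section 6 of \cite{ds}]\label{theta}
Assume $2^\nu < 2^{\nu^+}$. Let $C \subseteq \nu^+$ be a club, and let $f_\eta : \nu^+ \to \nu^+$ be given for each $\eta : \nu^+ \to 2$. Then there are $\eta, \eta'$ and $\delta \in C$ such that $\eta \rest \delta = \eta' \rest \delta$, $\eta (\delta) \neq \eta' (\delta)$, and $f_\eta \rest \delta = f_{\eta'} \rest \delta$.
\end{fact}

\section{Existential closure}\label{ec-sec}

Until the end of Section \ref{ap-sec}, we assume:

\begin{hypothesis}\label{hyp} \
\begin{enumerate}
\item $K$ is an AEC, $\sigma = \LS (K)$, and $\Phi$ is a blueprint for $K$.
\item The class $\Lambda$ of all cardinals in which $\Phi$ witnesses solvability is unbounded.
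\item $\chi_\ast \ge \sigma$ is such that $K_{\ge \chi_\ast}$ has no maximal models.
\end{enumerate}
\end{hypothesis}

\begin{notation}
Let $\sea$ be the union of the models $\EM (\alpha)$, $\alpha$ an ordinal. We write $(M, \ba) \to (N, \bb)$ if some embedding of $M$ into $N$ sends $\ba$ to $\bb$. Two such pairs are \emph{compatible} if they have arrows to a common pair.
\end{notation}

A model of size at least $\chi_\ast$ has an extension whose size is in $\Lambda$, so it embeds into $\sea$. We do not yet know that $\sea$ has any homogeneity.

Fix a cardinal $\kappa \ge \sigma$ for the rest of this section.

\begin{defin}
A \emph{pattern} is a pair $\pi = (\gamma, \ba)$, where $0 < \gamma < \kappa^+$ and $\ba$ is a $\kappa$-tuple from $\EM (\gamma)$. A tuple $\bb$ from $\EM (\beta)$ \emph{has pattern $\pi$} if $\bb = h (\ba)$ for some order embedding $h : \gamma \to \beta$.

For an infinite cardinal $\chi$, let $p_\chi (i) := \chi \cdot (i + 1)$ (ordinal product), and let
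$$\pi^\chi := \left(\EM (\chi \cdot (\gamma + 1)),\, p_\chi (\ba)\right).$$
\end{defin}

The patterns form a set, and every $\kappa$-tuple from $\sea$ has at least one pattern. The pair $\pi^\chi$ is obtained by inserting $\chi$ points into each cut of $\gamma$. Clearly $\pi^\chi \to \pi^{\chi'}$ when $\chi \le \chi'$.

\begin{lem}\label{pad}
Assume that $\bb$ has pattern $\pi$ in $\EM (\beta)$.
\begin{enumerate}
\item\label{pad1} If $\chi > \beta$, then $(\EM (\beta), \bb) \to \pi^\chi$.
\item\label{pad2} For every $\chi$, $\pi^\chi \to (\EM (\chi \cdot (\beta + 1)), p_\chi (\bb))$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h : \gamma \to \beta$ witness the assumption. Both arrows are induced by order embeddings.
\begin{enumerate}
\item Send $h (i)$ to $p_\chi (i)$. Send any other $\xi < \beta$ to $\chi \cdot i + 1 + \xi$, where $i$ is the ordinal $\{j < \gamma \mid h (j) < \xi\}$.
\item For $i \le \gamma$ and $\zeta < \chi$, send $\chi \cdot i + \zeta$ to $\chi \cdot \sup_{j < i} (h (j) + 1) + \zeta$. \qedhere
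\end{enumerate}
\end{proof}

\begin{defin} \
\begin{enumerate}
\item $(M, \bb)$ is \emph{below} the pattern $\rho$ if $(M, \bb) \to \rho^\chi$ for some $\chi$.
\item $\pi \leg \rho$ if $\pi^\chi$ is below $\rho$ for every $\chi$. This is a preorder. We call $\pi$ \emph{maximal} if $\pi \leg \rho$ implies $\rho \leg \pi$.
\item Using replacement, fix $\chi_0 \ge \chi_\ast + \kappa^+$ such that for all patterns $\pi$ and $\rho$, if $\pi^{\chi_0}$ is below $\rho$ then $\pi \leg \rho$. We say that $(M, \bb)$ is \emph{above} $\pi$ if $\pi^{\chi_0} \to (M, \bb)$.
\end{enumerate}
\end{defin}

\begin{remark}\label{basic}
The following are immediate from the definitions and Lemma \ref{pad}.(\ref{pad1}).
\begin{enumerate}
\item If $\|M\| \ge \chi_\ast$, then $(M, \bb)$ is below some pattern.
\item If $(M, \bb)$ is above $\pi$ and below $\rho$, then $\pi \leg \rho$.
\item If $(M, \bb)$ is below $\pi$ and $\pi \leg \rho$, then $(M, \bb)$ is below $\rho$, and there is $N \ge M$ such that $(N, \bb)$ is above $\rho$.
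\item Being above $\pi$ is preserved when the model is extended.
\end{enumerate}
\end{remark}

\begin{lem}\label{max}
For every pattern $\pi$ there is a maximal $\rho$ with $\pi \leg \rho$.
\end{lem}
\begin{proof}
Suppose not, and let $\theta$ be a cardinal larger than the number of patterns. We build a tuple $\bb$, an increasing chain $\seq{M_i : i < \theta}$, and patterns $\seq{\pi_i : i < \theta}$ such that:
\begin{enumerate}
\item $\pi_0 = \pi$, and $(M_i, \bb)$ is above $\pi_i$.
\item If $j < i$, then $\pi_j \leg \pi_i$ but not $\pi_i \leg \pi_j$.
\end{enumerate}

\step{This is enough} The $\pi_i$'s are distinct, contradicting the choice of $\theta$.

\step{This is possible} Let $(M_0, \bb) := \pi^{\chi_0}$. For $i > 0$, the pair $(\bigcup_{j < i} M_j, \bb)$ is below some $\rho$, and then $\pi_j \leg \rho$ for all $j < i$. In particular $\rho$ is not maximal. Take $\pi_i$ strictly larger than $\rho$, and get $M_i$ from Remark \ref{basic}.
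\end{proof}

\begin{thm}[Existential closure]\label{ec}
Let $\lambda \in \Lambda$, $\lambda \ge \chi_0$. Let $M$ be superlimit of size $\lambda$ and let $\bb$ be a $\kappa$-tuple from $M$.
\begin{enumerate}
\item\label{ec1} If $M \le M_1$ and $M \le M_2$, then $(M_1, \bb)$ and $(M_2, \bb)$ are compatible.
\item\label{ec2} If $M \le M_1$, $N \le M_1$ contains $\bb$, and $\|N\| < \lambda$, then $(N, \bb) \to (M, \bb)$.
\end{enumerate}
\end{thm}
\begin{proof} \

\step{Claim} Every $M_0 \in K_\lambda$ has a superlimit extension $M' \in K_\lambda$ such that for each $\kappa$-tuple $\bc$ from $M_0$, there is a maximal $\rho$ with $\rho^\lambda \to (M', \bc)$.

\step{Proof of Claim} Apply Remark \ref{basic} and Lemma \ref{max} to each $\kappa$-tuple from $M_0$ in turn, taking unions at limit stages. This gives $N_0 \ge M_0$, possibly larger than $\lambda$, such that $(N_0, \bc)$ is above a maximal pattern for every such $\bc$. Let $e : N_0 \to \sea$ be an embedding. By Lemma \ref{pad}.(\ref{pad1}), $(N_0, \bc)$ is below every pattern of $e (\bc)$. Hence all patterns of $e (\bc)$ are maximal.

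Now $e[M_0]$ is supported by a set of $\lambda$ ordinals, say of order type $\beta < \lambda^+$. Collapsing this set gives an embedding $e' : M_0 \to \EM (\beta)$. Each pattern of $e' (\bc)$ in $\EM (\beta)$ is a pattern of $e (\bc)$, so is maximal. By Lemma \ref{pad}.(\ref{pad2}), the embedding $p_\lambda \circ e'$ of $M_0$ into the superlimit $\EM (\lambda \cdot (\beta + 1))$ is as required. This proves the claim.

\smallskip

Iterate the claim $\kappa^+$ times. Since $\kappa^+ \le \lambda$, the union is isomorphic to $M$, and each of its $\kappa$-tuples appears at some stage. Thus there is a maximal $\rho$ with $\rho^\lambda \to (M, \bb)$.

Let $M_1 \ge M$. The pair $(M_1, \bb)$ is above $\rho$ and below some pattern, so by maximality it is below $\rho$. This gives (\ref{ec1}). For (\ref{ec2}), we get an arrow $(N, \bb) \to \rho^\chi$ for some $\chi$. The image of $N$ is supported by a set of fewer than $\lambda$ ordinals, which we may take to contain the first point of each of the intervals $[\chi \cdot i, \chi \cdot (i + 1))$ of the skeleton. Collapsing this set within each interval, we obtain $(N, \bb) \to \rho^\lambda \to (M, \bb)$.
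\end{proof}

By repeating entries, the theorem also applies to shorter tuples.

\section{Types}

\begin{defin}
For tuples $\ba, \bb$ from $\sea$ of the same (possibly infinite) length, write $\ba \equiv \bb$ if $(\EM (\alpha), \ba) \to (\sea, \bb)$ for every $\alpha$ supporting $\ba$.
\end{defin}

\begin{lem}\label{types}
The relation $\equiv$ is an equivalence relation and passes to subtuples. Moreover, for each $\kappa \ge \sigma$ there is $\lambda (\kappa) \in \Lambda$, $\lambda (\kappa) > \kappa + \chi_\ast$, such that (\ref{inv}) and (\ref{sat}) below hold whenever $M$ is superlimit and $\lambda (\kappa) \le \|M\| \in \Lambda$.
\begin{enumerate}
\item\label{inv} \underline{Invariance}: If $f, g : M \to \sea$ are embeddings and $\ba$ is a tuple from $M$ of size at most $\kappa$, then $f (\ba) \equiv g (\ba)$.
\item\label{ext} \underline{Extension}: If $\ba \equiv \bb$, then for every $\bc$ there is $\bd$ with $\ba \bc \equiv \bb \bd$.
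\item\label{sat} \underline{Saturation}: Assume $M \le \sea$. If $\ba$ from $M$ and $\bc$ from $\sea$ have size at most $\kappa$, then there is $\bd$ in $M$ with $\ba \bc \equiv \ba \bd$.
\end{enumerate}
\end{lem}
\begin{proof}
Reflexivity, transitivity, and passage to subtuples are clear. We claim that $\ba \equiv \bb$ if and only if $(\EM (\alpha), \ba)$ and $(\EM (\beta), \bb)$ are compatible for all large $\alpha$ and $\beta$. The forward direction is trivial. For the converse, given $\alpha$, take $\beta \in \Lambda$ high enough and apply Theorem \ref{ec}.(\ref{ec2}). Thus $\equiv$ is symmetric.

By the claim and Theorem \ref{ec}.(\ref{ec1}), invariance holds for all superlimits whose size is in $\Lambda$ and at least some $\lambda_1 \in \Lambda$. We may take $\lambda_1 > \kappa + \chi_\ast$.

For extension, take $\lambda \in \Lambda$ so large that it supports $\ba \bc$ and invariance applies to this tuple in $\EM (\lambda)$. Let $f : \EM (\lambda) \to \sea$ send $\ba$ to $\bb$. Comparing $f$ with the inclusion, we get $\ba \bc \equiv \bb f (\bc)$.

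For saturation, let $\lambda (\kappa) \in \Lambda$ be larger than $\lambda_1$. Let $W$ be a set of $\lambda_1$ ordinals supporting $\ba \bc$. Theorem \ref{ec}.(\ref{ec2}) gives $f : \EM (W) \to M$ fixing $\ba$, and by invariance $\ba \bc \equiv \ba f (\bc)$.
\end{proof}

\begin{defin}\label{tp-def}
Let $I$ be any linear order and let $\ba$ be a tuple from $\EM (I)$ of size at most $\kappa$. Pick a linear order $J \supseteq I$ with $|J| \ge \lambda (\kappa)$ and an embedding $e : \EM (J) \to \sea$. Let $\tp (\ba)$ be the $\equiv$-class of $e (\ba)$.
\end{defin}

This does not depend on $e$: apply invariance to a suborder of size $\lambda (\kappa)$ supporting $\ba$. It does not depend on $J$, because linear orders can be amalgamated. It follows that $\tp$ is preserved by the maps induced by order embeddings. For $\ba$ in $\sea$, $\tp (\ba)$ is just the $\equiv$-class of $\ba$.

The next lemma says that the position of new points of the skeleton is irrelevant. It plays the role of the failure of the order property.

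\begin{lem}\label{move}
Let $I_0 \subseteq I$ be linear orders and let $\bb$ be a tuple from $\EM (I_0)$. Let $r, s, s'$ be finite increasing tuples from $I$. Assume that $s$ and $s'$ are both disjoint from $I_0 \cup r$, and that $rs$ and $rs'$ have the same quantifier-free type in $I$. Then for every term $t$,
$$\tp (t (r, s) \bb) = \tp (t (r, s') \bb).$$
\end{lem}
\begin{proof}
We may assume $r \subseteq I_0$. From either $s$ or $s'$ one can reach their coordinatewise maximum by raising one coordinate at a time, starting with the last. So we may assume that $s'$ comes from $s$ by replacing one entry $x$ by some $x' > x$, and that no other entry of $rs$ is in $[x, x']$. Let $P := I_0 \cap (x, x')$. Suppose that the two types differ.

Let $\nu \ge \sigma$ be at least the size of $\bb$. There are linear orders $J_0 \subseteq J$ with $|J_0| \le \nu < |J|$ such that for all $j < j'$ in $J$, some $l \in J_0$ satisfies $j \le l < j'$. For example, let $\mu$ be least with $2^\mu > \nu$, order ${}^\mu 2$ lexicographically, and let $J_0$ consist of the sequences which are eventually $1$.

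Replace the interval $[x, x']$ of $I$ by the ordered sum $\sum_{j \in J} (\{x_j\} + P_j)$, where each $P_j$ is a copy of $P$. Let $c_j$ be the copy of $t (r, s)$ obtained by using $x_j$ for $x$. Let $\bb_l$ be the copy of $\bb$ obtained by using $P_l$ for $P$. Then $\tp (c_j \bb_l)$ is the first of our two types if $j \le l$, and the second if $j > l$. So the $c_j$'s have pairwise distinct types over $B := \seq{\bb_l : l \in J_0}$.

Embed this configuration into $\sea$ as in Definition \ref{tp-def}. The image of $B$ is supported by a set $W$ of at most $\nu$ ordinals. As $W$ is well-ordered, finite tuples of ordinals have at most $\nu$ quantifier-free types over $W$. Hence two of the images of the $c_j$'s are given by the same term, applied to tuples with the same quantifier-free type over $W$. These two have the same type over the image of $B$, a contradiction.
\end{proof}

\section{Averages}\label{avg-sec}

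Let $t, t'$ be terms and fix a quantifier-free type for $rs$. A \emph{witness} for these data is a tuple $\bb$ in some $\EM (I)$, with $I \supseteq rs$, such that $\bb$ has a support disjoint from $s$ and $\tp (t (r, s) \bb) \neq \tp (t' (r, s) \bb)$. There is only a set of possible data, so we can make the following choice.

\begin{notation}\label{kappa}
From now on, $\kappa \ge \sigma$ is a cardinal such that any data having a witness have one of length $\kappa$. Let $\lambda_0 := \lambda (\kappa^{++})$. For $\nu \in \Lambda$, let $K^\nu$ be the class of superlimits of size $\nu$.
\end{notation}

If $\lambda_0 \le \nu \in \Lambda$, then by invariance each tuple of size at most $\kappa^{++}$ in a member of $K^\nu$ has a well-defined type. It is computed by any embedding into $\sea$, and it is preserved by embeddings between members of $K^\nu$.

\begin{defin}
A \emph{block sequence} in $\EM (I)$ is a sequence of the form $\seq{t (r, s_j) : j < \alpha}$, where the $s_j$'s are pairwise disjoint (possibly empty) and all the $r s_j$ have the same quantifier-free type. A \emph{Morley sequence} is a sequence of length at least $\kappa^+$ which has the same type as a block sequence in $\sea$.
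\end{defin}

By the $\Delta$-system lemma, any sequence of elements of $\EM (I)$ whose length is a regular cardinal above $\sigma$ has a block subsequence of the same length.

\begin{lem}\label{morley}
Let $\bc = \seq{c_j : j < \alpha}$ be a Morley sequence in $\sea$.
\begin{enumerate}
\item For each $\kappa$-tuple $\bb$ from $\sea$ there is a type $\Av (\bc, \bb)$ such that $\tp (c_j \bb) = \Av (\bc, \bb)$ for all but at most $\kappa$ many $j$.
\item $\bc$ extends to Morley sequences of any greater length.
\end{enumerate}
\end{lem}
\begin{proof}
By extension, we may assume that $\bc$ is a block sequence. All but at most $\kappa$ of the $s_j$'s avoid a fixed support of $\bb$ of size at most $\kappa$, so Lemma \ref{move} gives the first part. For the second, apply $p_\chi$ for a large $\chi$. This preserves the type, and new blocks can now be placed just after the entries of $p_\chi (s_0)$.
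\end{proof}

Note that a subsequence of $\bc$ of length at least $\kappa^+$ is a Morley sequence with the same averages. We now show that every type over a superlimit is an average, and is determined by its small restrictions. No amalgamation is needed for this.

\begin{lem}\label{avg-lem}
Let $\lambda_0 \le \nu \in \Lambda$, let $N \le N'$ be in $K^\nu$, and let $c, d \in N'$.
\begin{enumerate}
\item\label{lc} \underline{Local character}: There is a Morley sequence $\bc$ of length $\kappa^+$ in $N$ such that $\tp (c \bb) = \Av (\bc, \bb)$ for all $\kappa$-tuples $\bb$ from $N$.
\item\label{tame} \underline{Tameness}: If $\tp (c \bb) = \tp (d \bb)$ for all $\kappa$-tuples $\bb$ from $N$, then $\gtp (c / N; N') = \gtp (d / N; N')$, computed in $K^\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $N$ is superlimit, there is an increasing continuous chain $\seq{S_i : i < \nu^+}$ in $K^\nu$ such that every pair $(S_{i + 1}, S_i)$ is isomorphic to $(N', N)$. Let $S$ be its union. We may assume that $S \le \EM (\alpha)$ for some $\alpha$. Let $H$ be an elementary submodel of size $\nu$ of a large enough fragment of the universe, with $\nu + 1 \subseteq H$, containing $\Phi$, $\EM (\alpha)$ with its skeleton and terms, and the chain. Let $\delta := H \cap \nu^+$ and $W := H \cap \alpha$. Then $S_\delta = S \cap H \subseteq \EM (W)$. We identify $(N', N)$ with $(S_{\delta + 1}, S_\delta)$.

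Write $c = t (r, s)$ and $d = t' (r, s)$, with $r \subseteq W$ and $s$ disjoint from $W$. Call a tuple $s'$ from $\alpha$ \emph{suitable} if $rs'$ has the same quantifier-free type as $rs$ and both $t (r, s')$ and $t' (r, s')$ are in $S$. We claim that $H$ contains pairwise disjoint suitable tuples $s_j$, $j < \kappa^+$. This is trivial if $s$ is empty. Otherwise, take in $H$ a maximal family of pairwise disjoint suitable tuples. If it had size at most $\nu$, it would be contained in $H$ and $s$ could be added to it. So it is larger, and the claim follows by elementarity.

Let $c_j := t (r, s_j)$ and $d_j := t' (r, s_j)$. These lie in $S \cap H = N$. A $\kappa$-tuple $\bb$ from $N$ has a support of size at most $\kappa$ inside $W$. So by Lemma \ref{move}, for all but at most $\kappa$ many $j$,
\begin{equation}\label{star}
c_j \bb \equiv c \bb \quad \text{and} \quad d_j \bb \equiv d \bb. \tag{$\ast$}
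\end{equation}
This proves (\ref{lc}).

Now assume the hypothesis of (\ref{tame}). Suppose that the data $t, t', rs$ have a witness. Then they have one of length $\kappa$, say $\bb^\ast$ in $\EM (I)$. Amalgamate the orders $I$ and $\alpha$ disjointly over $r$. In the amalgam, Lemma \ref{move} gives $\tp (c_j \bb^\ast) \neq \tp (d_j \bb^\ast)$ for all $j < \kappa^+$. By extension and saturation, there is $\bb$ in $N$ with the same type as $\bb^\ast$ over $\seq{c_j d_j : j < \kappa^+}$. By (\ref{star}), $c \bb \not\equiv d \bb$, a contradiction.

So there is no witness. In particular $c \bar{n} \equiv d \bar{n}$, where $\bar{n}$ enumerates $N$. Hence some embedding $f : N' \to \sea$ fixes $N$ and sends $c$ to $d$. Any set of $\nu$ ordinals supporting both $N'$ and $f[N']$ generates a member of $K^\nu$ which witnesses equality of the Galois types.
\end{proof}

Next, we realize averages inside EM models over arbitrary linear orders.

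\begin{lem}\label{realize}
Let $\lambda_0 \le \nu \in \Lambda$. Let $M \le \sea$ be isomorphic to $\EM (I)$, where $|I| = \nu^+$. Let $\bc$ be a Morley sequence of length $\kappa^+$ in $M$, and let $A \subseteq \sea$ have size at most $\nu$. Then there is $d \in M$ such that $\tp (d \bb) = \Av (\bc, \bb)$ for all $\kappa$-tuples $\bb$ from $A$.
\end{lem}
\begin{proof}
We identify $M$ with $\EM (I)$. By Definition \ref{tp-def}, this does not change the types of tuples of size at most $\kappa^{++}$.

\step{Step 1} Assume first that $A = \EM (I_0)$, where $I_0 \subseteq I$ has size $\nu$ and supports $\bc$. Let $I_1 \subseteq I_0$ be a support of $\bc$ of size $\kappa^+$. Let $I_2$ consist of $I_1$ and $\nu$ points of $I \setminus I_0$. Then $\EM (I_2) \in K^\nu$. By Lemma \ref{morley} and saturation, $\bc$ extends to a Morley sequence of length $\kappa^{++}$ inside $\EM (I_2)$.

Take a subsequence $\seq{t (r, s_j) : j < \kappa^{++}}$ which is a block sequence in $\EM (I_2)$. Discarding at most $\kappa^+$ terms, we may assume that the $s_j$'s avoid $I_1$, and hence avoid $I_0$. Let $\bb$ be a $\kappa$-tuple from $A$. By Lemma \ref{move}, $\tp (t (r, s_j) \bb)$ does not depend on $j$, so it must be $\Av (\bc, \bb)$. Thus $d := t (r, s_0)$ works.

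\step{Step 2} Now let $A$ be arbitrary. Write $I$ as an increasing union of sets $I^\xi$, $\xi < \nu^+$, each of size $\nu$ and supporting $\bc$. Let $d_\xi \in M$ be given by Step 1 for $\EM (I^\xi)$. Choose a subsequence $\bd$ of length $\nu^+$ which is a block sequence \emph{in $\sea$}, and whose blocks avoid a fixed set of $\nu$ ordinals supporting $A$. Let $\bd'$ consist of its first $\kappa^+$ terms.

Each $\kappa$-tuple $\bb'$ from $M$ lies in some $\EM (I^\xi)$, so $\Av (\bd, \bb') = \Av (\bc, \bb')$. Given a $\kappa$-tuple $\bb$ from $A$, apply saturation in a submodel of $M$ in $K^\nu$ to find $\bb'$ in $M$ with $\bc \bd' \bb \equiv \bc \bd' \bb'$. It follows that $\Av (\bd, \bb) = \Av (\bc, \bb)$. Finally, by Lemma \ref{move}, every term $d$ of $\bd$ satisfies $\tp (d \bb) = \Av (\bd, \bb)$ for all such $\bb$.
\end{proof}

\section{Transferring solvability upward}\label{up-sec}

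\begin{defin}
Let $\nu \in \Lambda$. A model $M$ is \emph{$\nu$-covered} if every subset of $M$ of size at most $\nu$ is contained in some $N \le M$ with $N \in K^\nu$.
\end{defin}

If $|I| \ge \nu$, then $\EM (I)$ is $\nu$-covered.

\begin{lem}\label{cover}
The union of an increasing chain of $\nu$-covered models is $\nu$-covered.
\end{lem}
\begin{proof}
Let $\seq{M_i : i < \delta}$ be the chain, with $\delta$ regular. Let $A$ be a subset of the union of size at most $\nu$. If $\delta > \nu$, then $A$ lies in some $M_i$. Otherwise, choose inductively $N_i \le M_i$ in $K^\nu$ containing $A \cap M_i$ and all earlier $N_j$'s. By coherence this is an increasing chain, and its union is as required.
\end{proof}

\begin{remark}\label{enough}
Let $\mu \ge \chi_\ast$. To prove that $\mu \in \Lambda$, it suffices to show that all the $\EM (I)$ with $|I| = \mu$ are isomorphic, and that their copies are closed under unions of chains of length less than $\mu^+$. Indeed, they have proper extensions. They are also universal, since any $M \in K_\mu$ embeds into $\sea$, and hence into $\EM (W)$ for some $W$ of size $\mu$.
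\end{remark}

\begin{thm}\label{succ}
Let $\lambda_0 \le \nu \in \Lambda$ and assume that $\EM (\nu)$ is an amalgamation base. Then $\nu^+ \in \Lambda$. Moreover, if $N_\ell \le M_\ell$ with $N_\ell \in K^\nu$ and $M_\ell \in K^{\nu^+}$ for $\ell = 1,2$, then every isomorphism $N_1 \cong N_2$ extends to an isomorphism $M_1 \cong M_2$.
\end{thm}
\begin{proof}
By universality of the superlimit, $K^\nu$ has amalgamation. Let $\delta \le \nu^+$ be regular. Let $M$ be the union of an increasing (possibly constant) chain $\seq{M_i : i < \delta}$, where each $M_i$ is isomorphic to $\EM (I_i)$ for some $I_i$ of size $\nu^+$. By Lemma \ref{cover}, $M$ is $\nu$-covered, so it is the union of an increasing continuous chain in $K^\nu$. By Fact \ref{sat-fact} and Remark \ref{enough}, it suffices to show that $M$ realizes $\gtp (c / N; N')$ whenever $N \le M$ and $N \le N'$ with $N, N' \in K^\nu$.

We may assume $M \le \sea$. Let $\bc$ in $N$ be given by Lemma \ref{avg-lem}.(\ref{lc}). We claim that some $M_i$ contains a Morley sequence of length $\kappa^+$ with the same averages as $\bc$.
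\begin{itemize}
\item \underline{Case 1: $\delta > \kappa^+$}. Then $\bc$ itself lies in some $M_i$.
\item \underline{Case 2: $\delta \le \kappa^+$}. By Lemma \ref{morley} and saturation, $\bc$ extends to a Morley sequence of length $\kappa^{++}$ inside $N$. Some $M_i$ contains $\kappa^{++}$ of its terms.
\end{itemize}

By Lemma \ref{realize} applied to $M_i$ and $A := N$, there is $d \in M_i$ with $\tp (d \bb) = \tp (c \bb)$ for all $\kappa$-tuples $\bb$ from $N$. Take $N'' \le M$ in $K^\nu$ containing $N$ and $d$. Amalgamate $N'$ and $N''$ over $N$ inside $K^\nu$. This preserves the types above, so by Lemma \ref{avg-lem}.(\ref{tame}), $d$ realizes $\gtp (c / N; N')$.
\end{proof}

\begin{thm}\label{up}
Let $\lambda_0 \le \lambda \in \Lambda$ and let $\mu > \lambda$. Assume that $\EM (\nu)$ is an amalgamation base for every $\nu \in \Lambda \cap [\lambda, \mu)$. Then $\mu \in \Lambda$.
\end{thm}
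\begin{proof}
We work by induction on $\mu$, so all cardinals in $[\lambda, \mu)$ are in $\Lambda$. The successor case is Theorem \ref{succ}. For limit $\mu$, call $M \in K_\mu$ \emph{covered} if it is $\nu$-covered for all $\nu \in [\lambda, \mu)$. As part of the induction, we prove that any two covered members of $K_\mu$ are isomorphic. This suffices by Lemma \ref{cover} and Remark \ref{enough}.

Let $M \in K_\mu$ be covered, and enumerate it in order type $\mu$. We build an increasing continuous chain $\seq{M_\nu : \lambda \le \nu < \mu}$ of submodels of $M$, indexed by cardinals, such that $M_\nu \in K^\nu$ contains the first $\nu$ elements of $M$. At $\lambda$ and at successors, use that $M$ is covered. At a limit $\nu > \lambda$, take the union. It has size $\nu$, and it is covered by Lemma \ref{cover} applied to tails of the chain. By the induction hypothesis it is isomorphic to $\EM (\nu)$.

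Given another covered $M' \in K_\mu$, resolve it in the same way. Start with any isomorphism $M_\lambda \cong M_\lambda'$. Extend it using the moreover part of Theorem \ref{succ} at successors and unions at limits. The result is an isomorphism $M \cong M'$.
\end{proof}

\section{Amalgamation}\label{ap-sec}

\begin{lem}\label{ap-meas}
Let $\theta > \sigma$ be measurable and let $\nu \ge \theta + \chi_\ast$. Then $\EM (\nu)$ is an amalgamation base.
\end{lem}
\begin{proof}
Let $U$ be a $\theta$-complete nonprincipal ultrafilter on $\theta$. There are fewer than $\theta$ terms, so the ultrapower of $\EM (I)$ is canonically $\EM (I^\theta / U)$. By Fact \ref{los}, any embedding $\EM (I) \to \EM (J)$ therefore extends to an embedding $\EM (I^\theta / U) \to \EM (J^\theta / U)$. If $|I| \ge \theta$, then $I^\theta / U$ properly extends $I$.

Let $\ba$ enumerate $\EM (\nu)$. For $\ell = 1,2$, let $N_\ell \ge \EM (\nu)$ and fix an embedding $f_\ell : N_\ell \to \EM (\alpha_\ell)$. Iterate the ultrapower, taking unions at limits. We obtain that $f_\ell \rest \EM (\nu)$ extends to an embedding $\EM (I) \to \EM (J_\ell)$, where $I \supseteq \nu$, $J_\ell \supseteq \alpha_\ell$, and $|I| \ge \lambda (\nu)$. Compose it with an embedding of $\EM (J_\ell)$ into $\sea$. By Definition \ref{tp-def}, $\tp (f_\ell (\ba)) = \tp (\ba)$.

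So $f_1 (\ba) \equiv f_2 (\ba)$, and there is $g : \EM (\alpha_1) \to \sea$ sending $f_1 (\ba)$ to $f_2 (\ba)$. Then $g \circ f_1$ and $f_2$ amalgamate $N_1$ and $N_2$ over $\EM (\nu)$.
\end{proof}

The next argument is Shelah's (see \cite[Theorem I.3.8]{shelahbook}).

\begin{lem}\label{ap-wgch}
If $\chi_\ast \le \nu \in \Lambda$ and $2^\nu < 2^{\nu^+}$, then $\EM (\nu)$ is an amalgamation base.
\end{lem}
\begin{proof}
Let $I^\ast$ be ${}^{<\omega} (\nu^+)$ with the lexicographic order. Every ordinal below $\nu^{++}$ embeds into $I^\ast$, so every member of $K_{\nu^+}$ embeds into $\EM (I^\ast)$. We identify the universe of the latter with $\nu^+$.

Suppose the lemma fails. Using that $\EM (\nu)$ is superlimit, build $M_\eta \in K^\nu$ for $\eta : i \to 2$ and $i < \nu^+$, increasing and continuous along branches, such that:
\begin{enumerate}
\item $M_\eta$ has universe $\nu \cdot (1 + i)$.
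\item $M_{\eta^\frown 0}$ and $M_{\eta^\frown 1}$ cannot be amalgamated over $M_\eta$.
\end{enumerate}
For $\eta : \nu^+ \to 2$, let $f_\eta$ embed the union along $\eta$ into $\EM (I^\ast)$. Apply Fact \ref{theta} to the club of $\delta$ with $\nu \cdot (1 + \delta) = \delta$. The resulting maps $f_\eta$ and $f_{\eta'}$ amalgamate the two successors of $M_{\eta \rest \delta}$, a contradiction.
\end{proof}

\section{A counterexample}\label{ex-sec}

We now drop Hypothesis \ref{hyp} and fix an infinite cardinal $\sigma$. We first define a coloring problem which always has a solution in certain cardinals and may have none in others. We then code it into an AEC.

\subsection{Systems and colorings}

\begin{defin}\label{system}
A \emph{system} is a nonempty structure $G$, partitioned into sorts $X$, $S$, and $F_n$ ($n < \omega$), with binary relations $E_k$ ($k < \omega$), $V_i$, $D_{i, j}$ ($i, j < \sigma$), and $P$, satisfying the following. We write $F := \bigcup_{n < \omega} F_n$.
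\begin{enumerate}
\item\label{s1} Each $E_k$ is the graph of a function $e_k : S \to X$. Distinct members of $S$ differ under some $e_k$.
\item\label{s2} The $V_i$'s partition $F \times X$. We write $f (x) = i$ for $V_i (f, x)$. Distinct members of the same $F_n$ differ at some $x \in X$.
\item\label{s3} If $D_{i, j} (f, g)$, then $f$ and $g$ are in the same $F_n$, and there is no $x \in X$ with $f (x) = i$ and $g (x) = j$.
\item\label{s4} If $P (f, x)$, then $f \in F$, $x \in X$, and there is no $y \neq x$ with $f (y) = 0$.
\end{enumerate}
A \emph{coloring} of $G$ is a map $c : G \to \sigma$, sending $X \cup S$ into $\omega$, such that:
\begin{enumerate}
\item[(a)] If $E_k (s, x)$, then $c (x) \le c (s)$.
\item[(b)] If $D_{i, j} (f, g)$, then $(c (f), c (g)) \neq (i, j)$.
\item[(c)] If $f \in F_n$, $P (f, x)$, and $c (x) \le n$, then $c (f) \neq 0$.
\end{enumerate}
\end{defin}

\begin{lem}\label{good}
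Let $\lambda > \sigma$ be a strong limit cardinal of cofinality $\aleph_0$. Then every system of size $\lambda$ has a coloring.
\end{lem}
\begin{proof}
By (\ref{s1}) and (\ref{s2}), $|G| \le 2^{|X| + \sigma}$, so $|X| = \lambda$. Write $X = \bigcup_{n < \omega} X_n$ and $S = \bigcup_{n < \omega} S_n$ as increasing unions of sets of size less than $\lambda$, with $e_k[S_n] \subseteq X_n$ for all $k$ and $n$. For $u \in X \cup S$, let $c (u)$ be the least $n$ with $u \in X_n \cup S_n$. Pick $x_n \in X \setminus X_n$, and let $c (f) := f (x_n)$ for $f \in F_n$.

Condition (a) holds by construction, and (b) follows from (\ref{s3}). For (c), if $c (x) \le n$ then $x \neq x_n$, so (\ref{s4}) applies.
\end{proof}

\begin{lem}\label{bad}
Let $\nu \ge \sigma$, and assume there is no measurable cardinal in $(\sigma, \nu]$. Then some system of size $2^\nu$ has no coloring.
\end{lem}
\begin{proof}
Let $X := \nu$. Let $S := {}^\omega \nu$, with $e_k$ the $k$th coordinate. Let each $F_n$ be a copy of ${}^\nu \sigma$, with the natural evaluation. Let $D_{i, j}$ and $P$ hold whenever (\ref{s3}) and (\ref{s4}) allow it. Suppose that $c$ is a coloring.

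By (a), $c$ is bounded on every countable subset of $X$. Hence it is bounded on $X$, say by $n$. Let
$$U := \{ f^{-1}[\{c (f)\}] \mid f \in F_n \}.$$
Every partition of $X$ into at most $\sigma$ pieces has a piece in $U$. By (b), any two members of $U$ (distinct or not) intersect. So $U$ contains exactly one of each pair of complementary sets, and it is closed upward. Given $A_i \in U$ for $i < \sigma$, partition $X$ into $\bigcap_{i < \sigma} A_i$ and the sets $(\bigcap_{j < i} A_j) \setminus A_i$. Only the first piece can be in $U$. Thus $U$ is a $\sigma^+$-complete ultrafilter.

For $x \in X$, let $f \in F_n$ be $0$ at $x$ and $1$ elsewhere. By (c), $c (f) \neq 0$, so $X \setminus \{x\} \in U$. Hence $U$ is nonprincipal. Its degree of completeness is then a measurable cardinal in $(\sigma, \nu]$, a contradiction.
\end{proof}

\subsection{The class}

By a \emph{graph}, we mean any structure with the sorts and binary relations of Definition \ref{system}, with no axioms except that the sorts partition it.

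Let $\mathbb{A}$ be the following graph of size $\sigma$. Its sorts $X$ and $S$ are copies of $\omega$, and each $F_n$ is a copy of $\sigma$. Each $V_i$ is all of $F \times X$. The relations $E_k \subseteq S \times X$, $D_{i, j} \subseteq \bigcup_n F_n \times F_n$, and $P \subseteq F \times X$ consist of the pairs of colors permitted by (a), (b), and (c) respectively. A coloring of a system is then the same as a sort-preserving homomorphism into $\mathbb{A}$.

\begin{defin} \
\begin{enumerate}
\item The \emph{code} of a graph $G$ is the structure $G^\ast$ whose elements are the vertices of $G$, together with one new element $w_{R, u, v}$ for each binary relation symbol $R$ and each $(u, v) \in R^G$. It has a unary predicate for each sort of vertices and, for each $R$, a unary predicate for the set of $w_{R, u, v}$'s. It also has two unary functions, which send $w_{R, u, v}$ to $u$ and to $v$ respectively and fix all other elements. The vocabulary further contains a unary predicate $Q$ and binary predicates $C_a$ ($a \in \mathbb{A}$), all of which are empty in $G^\ast$.
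\item For a set $Y$ and a map $c : Y \to \mathbb{A}$, let $G_c$ be the graph on $Y$ obtained by pulling back the sorts and relations of $\mathbb{A}$ along $c$. Let $M_c$ be $G_c^\ast$ with one more element $q$, the \emph{flag}. Here $Q = \{q\}$, and $C_a$ consists of the pairs $(q, y)$ with $c (y) = a$.
\item $K (\sigma)$ is the class of structures isomorphic either to the code of a system or to some $M_c$. It is ordered by substructure.
\end{enumerate}
\end{defin}

An inclusion between codes corresponds to an injective homomorphism of graphs. So an extension may add edges between old vertices. In $M_c$ all permitted edges are present, and nothing is left of the original relations except the colors.

\begin{lem}
$K (\sigma)$ is an AEC with $\LS (K (\sigma)) = \sigma$.
\end{lem}
\begin{proof}
The ordering is substructure and the vocabulary has size $\sigma$. So we only have to check closure under unions of chains and the L\"owenheim-Skolem-Tarski axiom.

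If some member of a chain has a flag, then all later members have the same flag. Their maps $c$ extend each other, and the union has the form $M_c$. Otherwise, the union codes the union of an increasing chain of systems. Clauses (\ref{s1}) and (\ref{s2}) hold in the union because the values $e_k (s)$ and $f (x)$ cannot change once defined. A failure of (\ref{s3}) or (\ref{s4}) involves finitely many vertices and edges, so it would appear at some stage.

Now let $A$ be a subset of a model, and let $Y$ be a nonempty set of at most $|A| + \sigma$ vertices containing those involved in $A$ (if the model has no vertices, it is finite and there is nothing to do). In $M_c$, take $M_{c \rest Y}$. In the code of a system, close $Y$ under the $e_k$'s and under a choice of witnesses for (\ref{s2}), and keep all edges between the resulting vertices. In both cases we get a submodel of size at most $|A| + \sigma$.
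\end{proof}

\begin{thm}\label{example} \
\begin{enumerate}
\item $K (\sigma)$ is solvable in every strong limit $\lambda > \sigma$ of cofinality $\aleph_0$.
\item If $\nu \ge \sigma$ and there is no measurable cardinal in $(\sigma, \nu]$, then $K (\sigma)$ has no universal model of size $2^\nu$. In particular it is not solvable in $2^\nu$.
\end{enumerate}
\end{thm}
\begin{proof} \
\begin{enumerate}
\item For a linear order $I$, let $M (I) := M_c$, where $c : I \times \mathbb{A} \to \mathbb{A}$ is the projection. Fix $a_0 \in \mathbb{A}$ and identify $i \in I$ with $(i, a_0)$. Expand $M (I)$ by a constant for the flag, the unary functions $(i, b) \mapsto (i, a)$ for $a \in \mathbb{A}$, and the binary functions $(u, v) \mapsto w_{R, u, v}$. Let all values not yet defined be the flag. Then $I$ generates the expansion and is indiscernible in it, uniformly in $I$. So $I \mapsto M (I)$ is given by a blueprint for $K (\sigma)$.

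Let $|I| = \lambda$. Up to isomorphism, $M (I)$ is the unique $M_c$ in which every fiber of $c$ has size $\lambda$. It has a proper extension, and its copies are closed under unions of chains of length less than $\lambda^+$. Every $M_c$ of size $\lambda$ embeds into it. If $G^\ast$ is the code of a system and has size $\lambda$, then $G$ has a coloring $c$ by Lemma \ref{good}, and $G^\ast$ is a substructure of $M_c$. Thus $M (I)$ is also universal.

\item Let $G$ be given by Lemma \ref{bad}. A universal model of size $2^\nu$ would contain a copy of $M (2^\nu)$, so it would have the form $M_c$. An embedding of $G^\ast$ into $M_c$, followed by $c$, would be a coloring of $G$. \qedhere
\end{enumerate}
\end{proof}

\section{The main theorems}\label{main-sec}

\begin{thm}\label{main}
Let $\sigma$ be an infinite cardinal. The following are equivalent:
\begin{enumerate}
\item\label{m1} There is a measurable cardinal above $\sigma$.
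\item\label{m2} Every AEC $K$ with $\LS (K) \le \sigma$ which is solvable in unboundedly many cardinals is solvable on a tail of cardinals.
\item\label{m3} There is $\mu$ such that every AEC $K$ with $\LS (K) \le \sigma$ which is solvable in some $\lambda \ge \mu$ is solvable in all $\lambda \ge \mu$.
\end{enumerate}
Consequently, Conjecture \ref{conj} holds if and only if there is a proper class of measurable cardinals.
\end{thm}
\begin{proof} \
\begin{itemize}
\item \underline{(\ref{m1}) implies (\ref{m2})}: Let $\theta > \sigma$ be measurable. Up to renaming there is only a set of blueprints for $K$, so a single one witnesses solvability in unboundedly many cardinals. By Fact \ref{los}, every model of size at least $\theta$ has a proper extension, namely its ultrapower. Thus Hypothesis \ref{hyp} holds with $\chi_\ast := \theta$. By Lemma \ref{ap-meas} and Theorem \ref{up}, every cardinal $\mu \ge \lambda_0$ is in $\Lambda$.

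\item \underline{(\ref{m2}) implies (\ref{m3})}: An AEC with $\LS (K) \le \sigma$ is determined by its models of size at most $\sigma$ and the ordering between them. So up to renaming there is only a set of such classes. For each one, choose a cardinal above which it is either always or never solvable. Let $\mu$ exceed all these cardinals.

\item \underline{(\ref{m3}) implies (\ref{m1})}: Assume there is no measurable above $\sigma$. By Theorem \ref{example}, $K (\sigma)$ is solvable in unboundedly many cardinals and fails to be solvable in unboundedly many cardinals. \qedhere
\end{itemize}
\end{proof}

\begin{remark}
The positive direction does not change the blueprint: one that works in unboundedly many cardinals works on a tail. In the negative direction there is not even a universal model in the bad cardinals. So allowing larger blueprints, or asking only for a superlimit, would not rescue the conjecture.
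\end{remark}

\begin{cor}\label{hanf}
Any threshold $\mu$ as in Theorem \ref{main}.(\ref{m3}) is at least the first measurable cardinal above $\sigma$. In particular, ZFC refutes Conjecture \ref{conj} with $\mu = \beth_{(2^\sigma)^+}$.
\end{cor}
\begin{proof}
By Theorem \ref{main}, if a threshold exists then there is a first measurable $\theta$ above $\sigma$. Let $\mu < \theta$. As $\theta$ is inaccessible, there is a strong limit $\lambda$ of cofinality $\aleph_0$ with $\mu + \sigma < \lambda < \theta$. By Theorem \ref{example}, $K (\sigma)$ is solvable in $\lambda$ but not in $2^\lambda$. Finally, $\beth_{(2^\sigma)^+} < \theta$.
\end{proof}

\begin{thm}\label{wgch}
Assume that $2^\nu < 2^{\nu^+}$ for all high-enough $\nu$. Let $K$ be an AEC whose maximal models are bounded in size. If $K$ is solvable in unboundedly many cardinals, then it is solvable on a tail of cardinals.
\end{thm}
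\begin{proof}
As before, Hypothesis \ref{hyp} holds for some blueprint. Apply Lemma \ref{ap-wgch} and Theorem \ref{up}, starting from a high-enough $\lambda \in \Lambda$.
\end{proof}

We do not know whether the cardinal arithmetic can be removed here. By Theorem \ref{up}, a positive answer to the following would suffice.

\begin{question}
Does Hypothesis \ref{hyp} imply, in ZFC, that $\EM (\nu)$ is an amalgamation base for all high-enough $\nu \in \Lambda$?
\end{question}

Our threshold comes from the axiom of replacement, and we have no explicit upper bound for it.

\begin{question}
Can the threshold in Theorem \ref{main}.(\ref{m3}) be taken to be the first measurable cardinal above $\sigma$?
\end{question}

\end{document}
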